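# Secant dimensions and identifiability of almost all Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Baur–Draisma–de Graaf conjecture for all but finitely many Grassmannians, including every Gr(k,m) with 16 ≤ k ≤ m/2. For the same Grassmannians we determine exactly the ranks at which a general skew-symmetric tensor has a unique decomposition. The main tool is a general theorem of Alexander–Hirschowitz type: an invariant variety in an irreducible representation has no defective secant variety, provided that the representation is large enough and a local third-order condition holds at one point. It also gives the exact generic rank of ordinary tensors in a wide range of formats.

## 1. Introduction

We work over ℂ. Let X ⊂ ℙ(V) be an irreducible nondegenerate variety, and put

$$N=\dim V,\qquad n=\dim X+1 .$$

Let $\sigma_r\subset V$ be the closure of the set of sums of r points of the affine cone over X. By Terracini's lemma, $\dim\sigma_r=\dim(T_{x_1}+\dots+T_{x_r})$ for general $x_i\in X$, where $T_x\subset V$ is the n-dimensional affine tangent space.

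We call X *nondefective* if $\dim\sigma_r=\min(rn,N)$ for **every** r. The generic rank is then ⌈N/n⌉. We call X *r-identifiable* if a general element of $\sigma_r$ is a sum of r points of the cone in only one way, up to order. This is impossible if rn > N.

For the Grassmannian $\mathrm{Gr}(k,m)\subset\mathbb P(\Lambda^k\mathbb C^m)$ of k-dimensional subspaces, $N=\binom mk$ and $n=k(m-k)+1$. We always assume 3 ≤ k ≤ m/2. Baur, Draisma and de Graaf [BDG] conjectured that Gr(k,m) is nondefective except for Gr(3,7), Gr(3,9) and Gr(4,8). This is the skew-symmetric analogue of the Alexander–Hirschowitz theorem [AH].

### Previous results

The conjecture is known for r ≤ 12 [Bor], and by computer for small m. Bernardi and Vanzo [BV] classified subgeneric identifiability for m ≤ 14. They found that a general tensor of rank 5 in $\Lambda^3\mathbb C^{10}$ has exactly two decompositions.

Bounds for arbitrary m were given in [AOP2] for k = 3 and in [MR] for all k. The best general result is due to Blomenhofer and Casarotti [BC]: for an invariant variety in an irreducible representation, $\sigma_r$ has the expected dimension if

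$$r\le N/n-n\qquad\text{or}\qquad r\ge N/n+n .$$

For smooth X, Massarenti and Mella [MM] deduce r-identifiability from $\dim\sigma_{r+1}=(r+1)n$.

These results leave open a growing interval of ranks around N/n, which is the interval that decides both the conjecture and the generic rank. To my knowledge, neither was known for any infinite family of Grassmannians with k ≥ 3. Moreover, the criterion of [MM] cannot reach r = ⌊N/n⌋, even assuming the conjecture.

### New results

**Theorem A.** *For all but finitely many pairs (k,m) with 3 ≤ k ≤ m/2:*

1. *Gr(k,m) is nondefective. In particular, the generic rank in $\Lambda^k\mathbb C^m$ is $\left\lceil \binom mk/(k(m-k)+1)\right\rceil$.*
2. *Gr(k,m) is r-identifiable if and only if rn < N.*

*More precisely, this holds whenever N ≥ 30n³, which includes all pairs with k ≥ 16. It also holds for k = 3 and all sufficiently large m.*

For the general theorem, let $\varphi(z_1,\dots,z_{n-1})\in V$ be a holomorphic lift of a chart of X around a smooth point, with n ≥ 3. Taking all derivatives at 0, put

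$$J=\langle\varphi,\ \partial_i\varphi,\ \partial_1\partial_i\varphi,\ \partial_2\partial_i\varphi : 1\le i\le n-1\rangle,\qquad F=J+\langle\partial_1^a\partial_2^{3-a}\varphi: 0\le a\le3\rangle .$$

We say that X satisfies **condition (C)** if, for some such φ, the space F has the largest possible dimension 3n+1. In that case dim J = 3n−3.

**Theorem B.** *Let V be an irreducible representation of a connected algebraic group G. Let X ⊂ ℙ(V) be an irreducible G-stable variety satisfying (C), and suppose N ≥ 30n³.*

1. *X is nondefective.*
2. *If moreover N ≥ 2n⁴ and the dual variety of X is a hypersurface, then X is r-identifiable whenever rn < N.*

Some local condition is necessary: ℙ¹×ℙ¹ embedded by O(2,2a) is defective for every a.

**Corollary C.** *Let X be the Segre variety in $\mathbb P(\mathbb C^{a_1}\otimes\dots\otimes\mathbb C^{a_k})$, where $2\le a_1\le\dots\le a_k$, and suppose N ≥ 30n³. Then X is nondefective. If n divides N, a general tensor has more than one decomposition of length N/n. If N ≥ 2n⁴ and $a_k-1\le\sum_{i<k}(a_i-1)$, then X is r-identifiable whenever rn < N.*

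In these ranges, this confirms the conjectures of [AOP1] on secant dimensions and of [HOOS] on perfect formats. The hypothesis N ≥ 30n³ holds for all but finitely many spaces $(\mathbb C^a)^{\otimes k}$ with k ≥ 4. Complete results on dimensions were known for k = 3 [Li], for a = 2 [CGG], and for Segre–Veronese varieties with all degrees at least 3 [ABGO].

The full conjecture of [BDG] is not proved here. Finitely many Grassmannians remain, all with k ≤ 15, and I have not computed the threshold for k = 3.

### Method

We let the points collide in triples. The limit of three tangent spaces is J together with three vectors, and these vectors can be moved *independently* along a twisted cubic spanning F/J.

Take g ≈ N/3n triples. The dimensions of the spaces J add up to about N−3g, and those of the spaces F to about N+g. Both totals are far enough from N for the approximate bounds of [BC] to apply. The freedom in the extra vectors then gives the exact answer.

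Collisions of fat points were used for secant problems, in a different way, in [Ga, GO]. The case k = 3 lies outside Theorem B and is treated separately in Section 5.

## 2. Two lemmas

Let G be a connected algebraic group and L a finite-dimensional G-module. A *G-family* is an irreducible, G-stable, locally closed subvariety of a Grassmannian of subspaces of L. General members of several families are always chosen independently, and families may be repeated.

The first lemma is the stationarity argument of Ådlandsvik [Åd], Nenashev [Ne] and Blomenhofer–Casarotti [BC], in the form we need.

**Lemma 1.**

(a) *Let $D_1,\dots,D_s$ be general members of G-families, with $\dim D_i\le d$ for i ≥ 2. Suppose $D_1\cap(D_2+\dots+D_s)\ne0$. Then one can add at most $\dim D_1-1$ further general members of the families of $D_2,\dots,D_s$ to the sum $D_2+\dots+D_s$, so that the result contains a fixed nonzero submodule Z. In particular,*

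$$\dim Z\le\sum_{i\ge2}\dim D_i+(\dim D_1-1)d .$$

(b) *If L is irreducible, then g general members of a G-family of d-dimensional subspaces span L whenever $gd\ge\dim L+\binom d2$.*

*Proof.* (a) Start with $S=D_2+\dots+D_s$. If adding a general member of one of these families enlarges $K=D_1\cap S$, add it. After at most $\dim D_1-1$ steps, no addition enlarges K.

Now K is unchanged when a summand of S is replaced by a new general member of its family. Indeed, both the old and the new intersection equal the one obtained by keeping both members. Replace all the summands, one at a time. We find that the fixed space K lies in a general sum of the same type as S. The vectors lying in a general sum of this type form a G-submodule Z, and Z ⊃ K ≠ 0.

(b) Let $S_j$ be a sum of j general members, and let $\kappa_j$ be the dimension of its intersection with another general member. Suppose $S_g\neq L$. By the argument in (a), if j ≤ g and $\kappa_j>0$, then $\kappa_j<\kappa_{j+1}$. So the nonzero numbers among $\kappa_0,\dots,\kappa_{g-1}$ are distinct and less than d. Hence $\dim S_g=gd-\sum_{j<g}\kappa_j\ge gd-\binom d2\ge\dim L$, a contradiction. ∎

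Let $T^{(i)}_x$ be the i-th osculating space at x, spanned by the derivatives of order at most i of a lifted chart. A functional $h\in T_x^\perp$ has a Hessian at x, which depends only on the restriction of h to $T_x^{(2)}$. The dual variety of X is a hypersurface if and only if, at a general point x, some such Hessian is nondegenerate [GKZ, Ch. 1]. This holds for Gr(k,m) with 3 ≤ k ≤ m/2 [KM].

The second lemma is the criterion of Chiantini and Ciliberto [CC].

**Lemma 2.** *Suppose that smooth points $x_1,\dots,x_r$ have independent tangent spaces, and that some h ≠ 0 annihilating these spaces has nondegenerate Hessian at $x_1$. Then X is s-identifiable for all s ≤ r.*

*Proof.* The hypothesis passes to smaller r, so take s = r. The tuples $(x_1,\dots,x_r,h)$ with independent tangent spaces annihilated by h form an irreducible variety of dimension N−r. By symmetry, all r Hessians of a general tuple are nondegenerate. The $x_i$ are then isolated singular points of the hyperplane section, so the projection to $V^*$ is generically finite.

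By Terracini's lemma, the image is dense in the dual cone of $\sigma_r$, which therefore has dimension N−r. By biduality, a general h in it is tangent to $\sigma_r$ along an r-dimensional linear space. This space must be $\langle x_1,\dots,x_r\rangle$.

Since $\dim\sigma_r=rn$, every decomposition of a general $p\in\sigma_r$ consists of smooth points whose tangent spaces span $T_p\sigma_r$. Taking a general h tangent at p shows that all decompositions of p have the same linear span. Finally, rn < N gives r ≤ codim X. By the trisecant lemma, the span of r general points contains no other point of X. ∎

## 3. Proof of Theorem B

Throughout this section, X satisfies the initial hypotheses of Theorem B. Fix φ as in (C). The condition is open, so we may assume that [φ(0)] is a general point of X. Let T ⊂ J be its tangent space.

For ξ in the $(z_1,z_2)$-plane ℂ², put $\tau(\xi)=\partial_\xi^3\varphi(0)$. These vectors span F modulo J.

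**Lemma 3.** *Let $\xi_1,\xi_2,\xi_3\in\mathbb C^2$ be pairwise independent. There are three points of X, depending on ε, such that every vector of $J+\langle\tau(\xi_1),\tau(\xi_2),\tau(\xi_3)\rangle$ is a limit, as ε → 0, of vectors in the sum of their tangent spaces.*

*Proof.* Choose a triangle $p_1,p_2,p_3\in\mathbb C^2$ with sides parallel to the $\xi_a$, and take the points $[\varphi(\varepsilon p_a)]$.

Let ψ be φ or one of the $\partial_i\varphi$. The sum of the tangent spaces contains the three vectors $\psi(\varepsilon p_a)$. Their limits and the limits of their difference quotients give $\psi(0)$, $\partial_1\psi(0)$ and $\partial_2\psi(0)$. These vectors span J.

For $f(s)=\varphi(\varepsilon p_a+s(p_b-p_a))$, the sum also contains

$$\varepsilon\bigl(f'(0)+f'(\varepsilon)\bigr)-2\bigl(f(\varepsilon)-f(0)\bigr)=\tfrac{\varepsilon^3}{6}\,\tau(p_b-p_a)+O(\varepsilon^4).$$

Dividing by ε³ gives the remaining vectors. ∎

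Theorem B(1) is the case D = 0 of the next statement.

**Proposition 4.** *Let D ⊂ V be any subspace of dimension δ ≤ 6n. For every r and general $x_1,\dots,x_r\in X$,*

$$\dim(D+T_{x_1}+\dots+T_{x_r})=\min(N,\ \delta+rn).$$

*Proof.* We may replace D by a general G-translate. It suffices to treat those r with |δ+rn−N| ≤ n. Write r = 3g+e with 0 ≤ e ≤ 2. Then

$$3gn\ge N-9n,\qquad\text{so}\qquad g\ge 10n^2-3\ge 9n^2. \tag{1}$$

Choose general $\gamma_1,\dots,\gamma_g\in G$, and put $J_i=\gamma_iJ$ and $F_i=\gamma_iF$. Let $T_1,\dots,T_e$ be general translates of T.

*Step 1: the sum $S_0=D+\sum J_i+\sum T_j$ is direct.* Otherwise some relation involves a $J_i$ or a $T_j$. Apply Lemma 1(a) with that summand as $D_1$. Since V is irreducible,

$$N\le(\delta+rn-3g)+3n\cdot6n\le N+n-27n^2+18n^2<N,$$

which is absurd.

*Step 2: $F_1+\dots+F_g=V$.* By (1) and n ≥ 3,

$$g(3n+1)\ge N-9n+9n^2\ge N+\binom{3n+1}2 .$$

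So Lemma 1(b) applies.

*Step 3.* Choose general $\xi_{ia}\in\mathbb C^2$ for 1 ≤ i ≤ g and 1 ≤ a ≤ 3, and put

$$S=S_0+\langle\gamma_i\tau(\xi_{ia})\rangle_{i,a}.$$

The parameter space of this construction is irreducible and symmetric in the indices i. Thus, for general parameters, S contains either all of the $F_i$ or none of them. By Step 2,

$$\text{either } S=V,\ \text{ or } S \text{ contains no } F_i. \tag{2}$$

If the 3g added vectors are independent modulo $S_0$, then dim S = δ+rn by Step 1.

Otherwise one of them, say $\gamma_i\tau(\xi_{ia})$, lies for general parameters in the span of $S_0$ and the other added vectors. That span does not depend on $\xi_{ia}$. It therefore contains $\gamma_i\tau(\xi)$ for all ξ, and so it contains $F_i$. Then S = V by (2).

In both cases dim S = min(N, δ+rn). By Lemma 3, every vector of S is a limit of vectors in a family of sums of D and r tangent spaces. Semicontinuity of rank completes the proof. ∎

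### Identifiability

Let $r_0$ be the largest integer with $r_0n<N$. Run the construction above with $r=r_0-1$ and $D=T_x$, where x is a general translate of [φ(0)]. Write $S_0=T_x\oplus S_1$, where $S_1=\sum J_i+\sum T_j$. Note that $\dim S_1\le N-3g$.

**Proposition 5.** *If the dual variety of X is a hypersurface and $T_x^{(2)}\cap S_1=0$, then X is r-identifiable for all $r\le r_0$.*

*Proof.* Every functional on $T^{(2)}_x/T_x$ extends to an element of $S_0^\perp$. So the elements of $S_0^\perp$ with nondegenerate Hessian at x form a dense open subset.

We have $\dim S=r_0n<N$. By (2), some $h\in S^\perp$ is nonzero on every $F_i$. For each i, the binary cubic $\xi\mapsto h(\gamma_i\tau(\xi))$ is then nonzero, and its roots are the three distinct points $[\xi_{ia}]$.

Perturb h slightly to an element $h'\in S_0^\perp$ with nondegenerate Hessian at x. The roots move to nearby points $[\xi'_{ia}]$. These define a space S′ that still has dimension $r_0n$ and is annihilated by h′.

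By Lemma 3, S′ is a limit, in the Grassmannian, of direct sums of $r_0$ tangent spaces, one of which is $T_x$. Hence h′ is a limit of functionals annihilating such sums. Close to the limit, their Hessians at x are nondegenerate. Apply Lemma 2. ∎

*Proof of Theorem B(2).* We have $\dim T_x^{(2)}\le n(n+1)/2$. If $T_x^{(2)}\cap S_1\neq0$, then Lemma 1(a) with $D_1=T_x^{(2)}$ gives

$$N\le N-3g+\tfrac12n(n+1)(3n-3).$$

But (1) and N ≥ 2n⁴ give $3g\ge2n^3-9>\frac32(n^3-n)$. So the intersection is zero, and Proposition 5 applies. ∎

When n divides N, one small example of non-uniqueness is enough to rule out uniqueness at the generic rank.

**Proposition 6.** *Suppose N = rn. Suppose some vector has two different decompositions $a_1+\dots+a_s=b_1+\dots+b_s$ with s ≤ 6, each consisting of smooth points of the cone with independent tangent spaces. Then X is not r-identifiable.*

*Proof.* Append the same r−s general points to both decompositions. Apply Proposition 4 with $D=\sum T_{a_i}$ and with $D=\sum T_{b_i}$. It shows that the addition map is a local biholomorphism at both resulting r-tuples. The tuples have the same sum and are not permutations of each other. So every vector in a Euclidean neighbourhood of that sum has at least two decompositions. ∎

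## 4. Grassmannians with N ≥ 30n³

Let E = ℂᵐ and X = Gr(k,E), with N ≥ 30n³. This inequality forces k ≥ 4 and m ≥ 16, so m−k ≥ 8.

For each fixed k ≥ 4, the inequality holds for large m. It holds for (k,m) = (16,32), because $\binom{32}{16}=601080390>30\cdot257^3$. Put l = m−k. Increasing l by one multiplies N by 1+k/(l+1) and multiplies n³ by less than (1+1/l)³. The second factor is the smaller when k,l ≥ 16. By symmetry in k and l, the inequality holds for all k,l ≥ 16. So it fails for only finitely many pairs with k ≥ 4.

### 4.1. Nondefectivity

Suppose a lifted chart is a sum of homogeneous terms $\varphi_0+\varphi_1+\cdots$ with values in independent subspaces of V. Let II be the polarization of $\varphi_2$. Then (C) holds if there are tangent vectors v, w such that:

* **(C2)** II(v,a)+II(w,b) = 0 only when (a,b) is a multiple of (w,−v);
* **(C3)** the four coefficients of the binary cubic $\varphi_3(sv+tw)$ are independent.

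Write $E=\langle e_1,\dots,e_k\rangle\oplus Y$ and use the chart

$$\varphi(z)=(e_1+z_1)\wedge\dots\wedge(e_k+z_k),\qquad z\in Y^k .$$

Take $v_1,v_2,v_3,w_1,w_2,w_3\in Y$ independent, and $v_j=w_j=0$ for j > 3. The coefficients of $\bigwedge_{i\le3}(sv_i+tw_i)$ are independent, which is (C3). The equation in (C2) reads

$$v_i\wedge a_j+w_i\wedge b_j=v_j\wedge a_i+w_j\wedge b_i\qquad(i\ne j). \tag{3}$$

Put $Y_i=\langle v_i,w_i\rangle$. Reducing (3) modulo $Y_j$ gives $a_j,b_j\in Y_i+Y_j$ for each i ≤ 3 with i ≠ j. Using two values of i, we get $a_j,b_j\in Y_j$.

For j ≤ 3, write $a_j=\alpha_jv_j+\beta_jw_j$ and $b_j=\gamma_jv_j+\delta_jw_j$. Then (3) says

$$\alpha_i+\alpha_j=\delta_i+\delta_j=\beta_j+\gamma_i=0\qquad(i\ne j,\ \ i,j\le 3).$$

So all $\alpha_j$ and $\delta_j$ vanish, and all $\beta_j$ and $-\gamma_j$ are equal. This proves (C2). By Theorem B(1), X is nondefective.

### 4.2. Identifiability when rn < N

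We check that $T_x^{(2)}\cap S_1=0$, so that Proposition 5 applies. Here $T_x^{(i)}=\Lambda^{k-i}x\wedge\Lambda^iE$. These spaces are the only nonzero submodules of $\Lambda^kE$ for the stabilizer P of x. Indeed, their successive quotients are pairwise non-isomorphic irreducible modules for the Levi subgroup, and the nilradical maps each onto the preceding one.

First, a general translate of J meets $T^{(2)}_x$ trivially. For k ≥ 5, it lies in $T^{(2)}_y$ for some y with y∩x = 0, and $T^{(2)}_y\cap T^{(2)}_x=0$. For k = 4, it lies in $\Lambda^3U\wedge E$, where U is a general translate of the 10-dimensional space $\langle e_i,v_i,w_i\rangle$. Then U∩x = 0, so $(\Lambda^3U\wedge E)\cap T^{(2)}_x=0$.

Suppose $T_x^{(2)}\cap S_1\ne0$. Then the images of the summands of $S_1$ in $V/T_x^{(2)}$ are dependent. Apply Lemma 1(a) to this P-module. It gives a sum $S_+$ of general translates of J and T with

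$$\dim S_+\le N-3g+9n^2\le N-18n^2,\qquad T_x^{(3)}\subset T_x^{(2)}+S_+ .$$

By homogeneity, we may fix a general $S_+$, and the inclusion then holds for general x. The image of $T_x^{(2)}$ in $V/S_+$ is therefore closed under differentiation in x, so it is constant. It contains the image of the cone over X, so it equals $V/S_+$. This gives 18n² ≤ n(n+1)/2, a contradiction.

### 4.3. Non-identifiability when rn = N

By [BV], a general element of $\sigma_5$ for Gr(3,10) has exactly two decompositions. In particular, five general tangent spaces of Gr(3,10) are independent, and each of the two decompositions is a general 5-tuple.

Write E = A⊕B⊕Y′ with dim A = 10 and dim B = k−3. Embed Gr(3,A) in X by x ↦ x⊕B. The tangent space of X at x⊕B is the sum of four spaces of different multidegrees:

$$\Lambda^2x\wedge A\wedge\Lambda^{k-3}B,\quad \Lambda^2x\wedge Y'\wedge\Lambda^{k-3}B,\quad \Lambda^3x\wedge A\wedge\Lambda^{k-4}B,\quad \Lambda^3x\wedge Y'\wedge\Lambda^{k-4}B .$$

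For five general x, the spaces of the first kind are independent, as just noted. For the other three kinds, specialize to the coordinate triples 123, 456, 789, 147, 258. Any two of these share at most one index, so the five spaces are spanned by disjoint sets of monomials.

Thus Proposition 6 applies. This proves Theorem A when N ≥ 30n³.

## 5. The Grassmannians Gr(3,m)

Now n = 3m−8 and $T_x=\Lambda^2x\wedge E$. As in [BO, AOP2], we specialize most points into a subspace W of fixed codimension. We also use special pairs of points outside W, each of which contributes one freely chosen decomposable vector to $\Lambda^3W$. These vectors reduce the error inherited from W, so the induction needs no base case.

Throughout, m is sufficiently large and the constants in O(·) are absolute.

### 5.1. The induction

Let t(m) be the largest number of general tangent spaces of Gr(3,m) that are independent, and put Δ(m) = N − n·t(m). Lemma 1(a) gives 0 ≤ Δ(m) ≤ n².

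Fix c = 300 and write E = W⊕C with dim C = c. Put

$$L=\Lambda^3E/\Lambda^3W,\quad t=t(m-c),\quad \Delta'=\Delta(m-c),\quad p=\min(\Delta',15m),\quad \ell=\dim L-3ct .$$

Then

$$t=\frac{m^2}{18}+O(m),\qquad \ell=\frac{cm^2}3+O(m),\qquad N=tn+\Delta'+\ell .$$

Let u be any integer with |un−ℓ−p| ≤ n. Then u = 100m/3+O(1), so u−2p ≥ 3m. We choose t+u points of Gr(3,E) as follows.

* **t inner points**, general in Gr(3,W). For such a point x, the image of $T_x$ in L is $\Lambda^2x\otimes C$, of dimension 3c.
* **u−2p single points**, general in Gr(3,E). Here x∩W = 0, so $T_x$ injects into L.
* **p linked pairs** $x=\langle a_1,a_2,a_3\rangle$, $y=\langle a_1+w_1,a_2+w_2,a_3+w_3\rangle$, with $a_i\in E$ and $w_i\in W$ general.

For a linked pair, put U = x⊕y and $z=U\cap W=\langle w_1,w_2,w_3\rangle$. Choose a complement U′ of U with W = z⊕(U′∩W). Then

$$T_x\oplus T_y=\Lambda^3U\oplus\bigl((\Lambda^2x\oplus\Lambda^2y)\otimes U'\bigr).$$

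The space $\Lambda^2z$ projects injectively to the summand x⊗y of $\Lambda^2U$. Hence $(T_x\oplus T_y)\cap\Lambda^3W=\Lambda^3z$. Note that z is a general point of Gr(3,W).

An *outer piece* is the image in L of $T_x$ for a single point, or of $T_x\oplus T_y$ for a linked pair. Its dimension is n or 2n−1, respectively.

**Proposition 7.** *The images in L of the t+u tangent spaces span a subspace of dimension min(dim L, un−p+3ct). If this subspace is proper, some element of its annihilator has nondegenerate Hessian at one of the single points.*

*Proof of Theorem A for k = 3, given Proposition 7.* The sum of the tangent spaces contains t general tangent spaces of Gr(3,W) and p general points of its cone. Since p ≤ Δ′, these span a subspace of $\Lambda^3W$ of dimension t(n−3c)+p. By Proposition 7, the whole sum has dimension at least

$$tn+\min(\ell+p,\ un). \tag{4}$$

Take u = ⌊(ℓ+p)/n⌋. Then the t+u tangent spaces are independent, so Δ(m) < Δ′−p+n. Thus

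$$\Delta(m)\le\max\bigl(\Delta(m-c)-12m,\ 3m\bigr).$$

Iterating in each residue class modulo c gives Δ(m) ≤ 3m for all large m.

For large m we therefore have p = Δ′, and (4) equals min(N, (t+u)n). Taking u to be the floor and the ceiling of (ℓ+p)/n proves nondefectivity. Taking u = ⌈(ℓ+p)/n⌉−1 makes t+u the largest integer r with rn < N. Proposition 7 and Lemma 2 then give identifiability for all such r.

Finally, $162N=(n+8)(n+5)(n+2)\equiv80 \pmod n$. So rn = N does not occur for n > 80. ∎

### 5.2. Imposing an isotropic 3-space

Let W ⊂ E′ and C′ be vector spaces, with dim C′ = c′. Write an element $h\in\mathrm{Hom}(C',\Lambda^2E'^*)$ as $v\mapsto h_v$. Call h *thick* if $h_v|_W$ has rank at least 3c′ for every v ≠ 0. This is a Zariski open condition.

**Lemma 8.** *Let $\mathcal U\subset\mathrm{Hom}(C',\Lambda^2E'^*)$ be a linear subspace, and let $\mathcal A$ be a coset of $W^3$ in $E'^3$. For $a\in\mathcal A$, put*

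$$\mathcal U_a=\{h\in\mathcal U: h_v(a_i,a_j)=0\text{ for all }v,i,j\}.$$

*Suppose $\mathcal U_a$ contains a thick element for general a. Then, for general a, it has codimension 3c′ in $\mathcal U$ and meets any prescribed nonempty Zariski open subset of $\mathcal U$.*

*Proof.* Let $f_h:\mathcal A\to(C'^*)^3$ be the map given by these 3c′ equations. If $f_h$ is not a submersion at a, then a is a critical point of

$$q(a)=h_{v_1}(a_2,a_3)+h_{v_2}(a_3,a_1)+h_{v_3}(a_1,a_2)$$

for some $[v_1:v_2:v_3]\in\mathbb P^{3c'-1}$.

Let h be thick. The quadratic part of q has rank at least 6c′, as one sees by restricting it to two of the three copies of W. So the critical set of q has codimension at least 6c′. Letting the $v_i$ vary, the critical locus of $f_h$ has codimension at least 3c′+1. Every component of $f_h^{-1}(0)$ has codimension at most 3c′, so $f_h$ is a submersion at its general point.

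Over the open subset of $\mathcal A$ where $\dim\mathcal U_a$ is minimal, the pairs (h,a) with $h\in\mathcal U_a$ form a vector bundle I. Choose (h,a) ∈ I with h thick, and move a slightly inside $f_h^{-1}(0)$ so that $f_h$ is a submersion at a. At this point I has codimension 3c′ in $\mathcal U\times\mathcal A$, and the projection $I\to\mathcal U$ is a submersion, hence dominant. Since I is irreducible, both claims follow. ∎

### 5.3. Proof of Proposition 7

*Step 1: approximate bounds in quotients.* Fix a subspace A ⊂ E with A∩W = 0 and dim A ≤ 3. Put c′ = c − dim A and $L_A=\Lambda^3(E/A)/\Lambda^3W$. We claim:

(i) the images of general outer pieces in $L_A$ are independent;

(ii) together with the images of j general inner tangent spaces, they span a subspace of codimension at most

$$\max\Bigl(0,\ \frac{c'm^2}2-\frac{cm^2}3-3c'j\Bigr)+O(m).$$

The images of the outer pieces are general outer pieces for W ⊂ E/A, and their dimensions add up to un − O(m). As in §4.2, every nonzero submodule of $L_A$ for the stabilizer of W contains $M_A=\Lambda^2W\otimes E/(A+W)$. This module has dimension c′m²/2+O(m) and codimension O(m).

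If (i) failed, Lemma 1(a) would give

$$148.5\,m^2-O(m)\le\dim M_A\le un+4n^2=136\,m^2+O(m),$$

which is false. So any relation among the spaces in (ii) involves an inner space, which has dimension 3c′. By Lemma 1(a), there is no such relation as long as $un+3c'j+6cn<\dim M_A$. This gives (ii) in that range. For larger j, the codimension is O(m) by monotonicity.

*Step 2: reduction to 2-forms.* Let B ⊂ L be the sum of the outer pieces. By (i), dim B = un−p.

The quotient $L/(\Lambda^2W\otimes C)$ is spanned by the tangent spaces at the $\binom c3$ coordinate 3-spaces of C. We have at least $3m\ge\binom c3$ general single points, so B surjects onto this quotient.

Regard $h\in\mathcal W:=B^\perp$ as a 3-form on E vanishing on W, and put $h_v=h(v,\cdot,\cdot)|_W$ for v ∈ C. The surjectivity just proved shows that this embeds $\mathcal W$ in $\mathrm{Hom}(C,\Lambda^2W^*)$.

Let $\mathcal W_j\subset\mathcal W$ be the subspace where all $h_v$ vanish on the first j inner points. The annihilator in Proposition 7 is $\mathcal W_t$. Let $\Sigma_j\subset\mathcal W_j$ be the closed cone of non-thick elements.

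*Step 3: with θ = 18j/m², we have*

$$\dim\Sigma_j\le\max\bigl(0,\ (c-1)(1-\theta)-2\bigr)\frac{m^2}6+O(m). \tag{5}$$

For 0 ≠ v ∈ C, let b(v) be the dimension of the space of $h\in\mathcal W_j$ with h(v,·,·) = 0 on all of E. This is the codimension considered in (ii), for A = ⟨v⟩. So for fixed v and a general configuration, b(v) is bounded by the right side of (5).

We need this bound for all v at once. Let Ω be the product of the parameter spaces of the outer pieces and the j inner points. Let b be the value of $\max_vb(v)$ at a general point of Ω. The closed subset {b(v) ≥ b} of Ω×ℙ(C) dominates Ω. So its fibre over some v has an irreducible component of codimension at most c−1 in Ω.

Such a subvariety dominates the product of all but at most c−1 of the factors of Ω. To see this, add the factors one at a time, and discard each factor for which the dimension of the projection grows by less than the dimension of that factor.

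Discarding c−1 pieces increases the bound in (ii) by only O(m). Hence b is also bounded by the right side of (5).

Now let $h\in\Sigma_j$. Some $h_v$ with v ≠ 0 has rank less than 3c. The pair $(v,h_v)$ depends on O(m) parameters. Once it is fixed, the extension h(v,·,·) of $h_v$ to E depends on at most cm parameters. Once that is fixed, h depends on at most b parameters. This proves (5).

*Step 4: for every j ≤ t, the space $\mathcal W_j$ is zero or contains a thick element.* Counting conditions gives

$$\dim\mathcal W_j\ge\dim L-un-3cj=c(1-\theta)\frac{m^2}6-O(m).$$

If θ ≤ 1−1/c, this exceeds the bound (5) by at least m²/6 − O(m). So $\mathcal W_j\ne\Sigma_j$.

For the remaining j, put $j_0=\lceil(1-2/c)m^2/18\rceil$. By (5), $\dim\Sigma_{j_0}=O(m)$. A nonzero 2-form does not vanish on a general 3-space. So each further general inner point lowers $\dim\Sigma_j$ by at least one, until $\Sigma_j=\{0\}$. If θ > 1−1/c, then $j-j_0\ge m^2/(18c)-1$, and so $\Sigma_j=\{0\}$.

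*Step 5: the dimension.* By Step 4 and Lemma 8, $\mathcal W_j$ has codimension 3c in $\mathcal W_{j-1}$ whenever $\mathcal W_j\neq0$. Thus $\dim\mathcal W_t=\max(0,\dim\mathcal W-3ct)$, which is the first assertion of Proposition 7.

Lemma 8 also shows that $\mathcal W_t$, if nonzero, meets any prescribed nonempty open subset of $\mathcal W$. It remains to find an element of $\mathcal W$ with nondegenerate Hessian at a single point x.

*Step 6: the Hessian.* The space $T^{(2)}_x=x\wedge\Lambda^2E$ injects into L, and its image is the kernel of $L\to L_x$. Apply (i) with A = x to the other outer pieces. On each piece, the kernel of this map is spanned by the spaces $\Lambda^2y\wedge x$ for its one or two points y. Hence

$$B\cap T^{(2)}_x=T_x+\sum_y\Lambda^2y\wedge x,$$

where y runs over the other u−1 outer points.

Now $T_x^{(2)}/T_x=x\otimes\Lambda^2(E/x)$. So the restrictions of elements of $\mathcal W$ to $T_x^{(2)}$ are exactly those elements of

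$$H=\mathrm{Hom}\bigl(x,\Lambda^2(E/x)^*\bigr)$$

whose 2-forms vanish on the images of all these y.

Impose these conditions one point at a time. Given the earlier points, each new point has a basis that is general in a coset of W³. This includes the second member of a linked pair. Every subspace obtained has codimension at most 9u = O(m) in H. The non-thick elements of H have codimension at least m²/2 − O(m). So Lemma 8 applies at every stage, with E′ = E/x and C′ = x.

The elements with nondegenerate Hessian form a nonempty open subset of H, because the dual variety of Gr(3,m) is a hypersurface. By Lemma 8, the final subspace meets this subset. ∎

This completes the proof of Theorem A.

## 6. Ordinary tensors

*Proof of Corollary C.* Each $a_i$ is at most n. So N ≥ 30n³ forces either k ≥ 5, or k = 4 and $a_1\ge30$.

Use the chart $\bigotimes(e_i+z_i)$ with $z_i\in Z_i=\mathbb C^{a_i-1}$. It is the restriction of the chart in §4.1, with $Y=\bigoplus Z_i$. For k = 4, the computation there proves (C), with $v_i,w_i$ chosen in $Z_i$.

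For k ≥ 5, take $0\ne v_i\in Z_i$ and $w_i=\lambda_iv_i$, with the $\lambda_i$ distinct. The products of three distinct linear forms $s+\lambda_it$ span all binary cubics, which gives (C3).

By (3), a solution of the equation in (C2) has components $\alpha_jv_j$ and $\beta_jv_j$, where the symmetric matrix

$$M_{ij}=\alpha_i+\alpha_j+\lambda_i\beta_j+\lambda_j\beta_i$$

is diagonal. The bilinear form M vanishes on $K=\{\xi:\sum\xi_i=\sum\lambda_i\xi_i=0\}$. For each i, the space K contains two vectors whose supports have size three and meet only in i. So $M_{ii}=0$, and M = 0. As an identity of quadratic forms, this says

$$\Bigl(\sum\xi_i\Bigr)\Bigl(\sum\alpha_i\xi_i\Bigr)+\Bigl(\sum\lambda_i\xi_i\Bigr)\Bigl(\sum\beta_i\xi_i\Bigr)=0 .$$

Hence $(\alpha_i,\beta_i)_i$ is a multiple of $(\lambda_i,-1)_i$, which is (C2).

Theorem B now gives nondefectivity. It also gives identifiability, since the dual variety is a hypersurface when $a_k-1\le\sum_{i<k}(a_i-1)$ [GKZ, Ch. 14].

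Finally, suppose n divides N. A general tensor of rank 5 in $(\mathbb C^2)^{\otimes5}$ has exactly two decompositions [BoC], and so does a general tensor of rank 6 in $(\mathbb C^4)^{\otimes3}$ [CO]. Embed the first example if k ≥ 5, and the second if k = 4. In each decomposition, the tangent spaces are independent in the small format, and the summands stay independent when any one tensor factor is omitted. So the tangent spaces are independent in the large format too. Apply Proposition 6. ∎
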